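\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\CZ}{CZ}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\bridge}{bridge}
\DeclareMathOperator{\braid}{braid}
\DeclareMathOperator{\trunk}{trunk}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Bridge index equals braid index, unless an unknotted orbit fails to twist}
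\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Krishna and Morton conjectured that the bridge index and the braid index of an L-space knot agree. We prove this equality for every hyperbolic L-space knot, and indeed every hyperbolic fibered strongly quasipositive knot, unless the suspension flow of its monodromy has an unknotted closed orbit with degeneracy slope zero and period at most the bridge index. We do not know whether an L-space knot can have such an orbit.

The result comes from a dichotomy for arbitrary closed Reeb orbits in the tight $3$--sphere. It also shows that bridge index, braid index and half the trunk coincide for all closed orbits of dynamically convex Reeb flows and of volume-preserving right-handed flows.
\end{abstract}

\maketitle

\section{Introduction}

A knot in $S^3$ is an \emph{L-space knot} if some positive surgery on it is an L-space. These knots are fibered~\cite{Ghiggini,Ni07} and strongly quasipositive; equivalently, their open books support the tight contact structure~\cite{Hedden}. The familiar examples close positive braids. However, Baker and Kegel found a hyperbolic one that does not~\cite{BK}, and Himeno found infinitely many~\cite{Himeno1}. So whatever L-space knots have in common as closed braids has to be explained without a positive word.

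Krishna and Morton proposed one such common feature: the bridge index of an L-space knot should equal its braid index~\cite[Conjecture 1.8]{KM}. They proved this for L-space knots that close a positive braid containing a full twist and for the Baker--Kegel knots, and they showed that it passes to cables. Himeno removed the L-space hypothesis from the first of these results~\cite{Himeno2}. The method starts from an explicit braid and bounds the bridge index from below by the knot Floer torsion order~\cite{JMZ}. For a general L-space knot there is no braid to start from. We go in the other direction, starting from a bridge position and finding a braid axis among the periodic orbits of the monodromy.

It is natural to work with the trunk~\cite{Ozawa}. Consider Morse functions $h$ on $S^3$ with two critical points, both off $K$, such that $h|_K$ is Morse. Then $\trunk(K)$ is the minimum, over all such $h$, of the largest number of points in which a level sphere transverse to $K$ meets $K$. Every knot satisfies
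\begin{equation}\label{eq:basic}
\tfrac12\trunk(K)\leq \bridge(K)\leq \braid(K).
\end{equation}
For a hyperbolic fibered knot $K$, the \emph{monodromy flow} is the suspension flow of the pseudo-Anosov monodromy on $S^3-K$. The \emph{period} of a closed orbit is its linking number with $K$. The stable leaves of the orbit cut out its \emph{degeneracy slope} on the boundary of a tubular neighborhood. We call the orbit \emph{untwisted} if this slope is the Seifert longitude.

\begin{theorem}\label{thm:fibered}
Let $K$ be a hyperbolic fibered strongly quasipositive knot, for example a hyperbolic L-space knot, and let $b=\frac12\trunk(K)$. Then the monodromy flow has an unknotted closed orbit of period at most $b$. Either one of these orbits is untwisted, or
\[\bridge(K)=\braid(K)=b.\]
\end{theorem}

The first alternative cannot be dropped. The knot $10_{145}$ is hyperbolic, fibered and strongly quasipositive, with bridge index $3$ and braid index $4$; see~\cite{KM}. On the other hand, for any given knot only finitely many orbits have to be examined.

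\begin{corollary}\label{cor:lspace}
Suppose an L-space knot has bridge index smaller than its braid index. Then it is equal to, or is an iterated satellite of, a hyperbolic L-space knot $J$ whose monodromy flow has an untwisted unknotted orbit with period between $2$ and $\bridge(J)$.
\end{corollary}

\begin{proof}
The two indices agree for torus knots~\cite{Schubert}. A satellite L-space knot $K$ has an L-space knot $J$ as companion~\cite{HRW} and a braided pattern~\cite{BM}, say with $n$ strands. Taking $n$ parallel copies of a minimal braid for $J$ and inserting the pattern gives $\braid(K)\leq n\braid(J)$, while $\bridge(K)\geq n\bridge(J)$ by~\cite{Schubert}. So if the indices agree for $J$, they agree for $K$. By induction on the genus we reach a hyperbolic counterexample, to which Theorem~\ref{thm:fibered} applies. Its monodromy has no interior fixed points~\cite{Ni22,GS}, so the period is at least $2$.
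\end{proof}

This falls short of the conjecture of Krishna and Morton, which remains open. A negative answer to the following question would prove it.

\begin{question}
Can the monodromy flow of a hyperbolic L-space knot have an untwisted unknotted orbit?
\end{question}

Theorem~\ref{thm:fibered} is a special case of a statement about Reeb flows. Let $\lambda$ be a contact form on $S^3$. Its contact structure $\xi$ has a global trivialization, unique up to homotopy. For a closed Reeb orbit $\gamma$, let $\rho(\gamma)\in\R$ be the rotation number of the linearized flow in this trivialization. When $\gamma$ is nondegenerate its Conley--Zehnder index is $\CZ(\gamma)=\lfloor\rho(\gamma)\rfloor+\lceil\rho(\gamma)\rceil$. When $\gamma$ is simple, its rotation number relative to the Seifert framing is $\rho(\gamma)+\slk(\gamma)$, where $\slk$ is the self-linking number. We call this the \emph{twisting} of $\gamma$. An \emph{untwisted unknot} is a simple unknotted closed orbit with $\slk=-1$ and $\rho=1$, so that its twisting is zero.

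\begin{theorem}\label{thm:reeb}
Let $\lambda$ be any contact form on the tight $3$--sphere, let $K$ be a nontrivial knot that is a closed Reeb orbit of $\lambda$, and let $b=\frac12\trunk(K)$. Then there is an unknotted closed orbit $\gamma$ with $0\leq\lk(\gamma,K)\leq b$. Either $\gamma$ can be chosen to be an untwisted unknot, or
\[\bridge(K)=\braid(K)=b.\]
\end{theorem}

Two well-studied classes of flows have no untwisted unknots. A Reeb flow on the tight $S^3$ is \emph{dynamically convex} if $\rho>1$ for every closed orbit. The Hamiltonian flow on any strictly convex hypersurface in $\R^4$ is an example~\cite{HWZconvex}. A flow on $S^3$ is \emph{right-handed}, in the sense of Ghys, if any two invariant measures link positively~\cite{Ghys}. In particular each of its closed orbits has positive twisting. See~\cite{Convex26} for recent work relating the two classes.

\begin{corollary}\label{cor:flows}
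If a knot $K$ is a closed orbit of a dynamically convex Reeb flow on $S^3$, or of a volume-preserving right-handed flow on $S^3$, then $\frac12\trunk(K)=\bridge(K)=\braid(K)$.
\end{corollary}

\begin{proof}
This is clear for the unknot, and the dynamically convex case is immediate from Theorem~\ref{thm:reeb}. A volume-preserving right-handed flow is a reparametrized Reeb flow~\cite{Prasad}, so we only need the contact structure to be tight. If it were overtwisted, then nondegenerate approximations of the contact form would have untwisted unknots of bounded action by~\cite[Theorems 1.2 and 1.12]{CW}. By Lemma~\ref{lem:limit} below, so would the form itself.
\end{proof}

We prove Theorem~\ref{thm:reeb} by the method of filling with holomorphic disks, due to Eliashberg~\cite{Eliashberg} and Hofer~\cite{Hofer}. Hofer, Wysocki and Zehnder showed that a nondegenerate form on the tight $S^3$ has an unknotted orbit of index $2$ or $3$~\cite{HWZunknotted}, and Cioba and Wendl generalized this~\cite{CW}. Geiges and Zehmisch bounded the action of an orbit by filling the round level spheres of $S^3$~\cite{GZ}. Dehornoy and Rechtman, followed by Lambert-Cole, found unknotted orbits under the assumption that an asymptotic version of the trunk is attained~\cite{DR,LC}. What we add is control of the linking number with a prescribed orbit, in terms of the knot type of that orbit alone.

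The difficulty is that a sweepout adapted to $K$ knows nothing about $\xi$, and straightening it by a global isotopy may create intersections with $K$. We avoid the global isotopy as follows.
\begin{itemize}
\item In Section~\ref{sec:shells} we straighten the level spheres a few at a time, without changing how they meet $K$.
\item In Section~\ref{sec:planes} we show that a holomorphic plane of low index meeting $\R\times K$ at most $b$ times yields the desired orbit.
\item In Section~\ref{sec:filling} we show that without such a plane each straightened sphere would have a preferred side, and that these sides cannot be chosen consistently.
\end{itemize}
Finally, Section~\ref{sec:monodromy} deduces Theorem~\ref{thm:fibered}.

\section{A sweepout by spheres with two singular points}\label{sec:shells}

Until Section~\ref{sec:monodromy}, we let $\lambda$, $K$ and $b$ be as in Theorem~\ref{thm:reeb}, and we write $R$ for the Reeb field. Choose a function $h$ realizing the trunk, with level spheres $S_t$. Every sphere below separates the minimum of $h$ from the maximum, so it has a \emph{south} side and a \emph{north} side.

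A \emph{box} is a compact region in $S^3-K$ with coordinates $(w,z)$, where $w=x+iy$ satisfies $|w|\leq r<1$ and $z$ ranges over an interval, in which
\[\lambda=dz+2(x\,dy-y\,dx).\]
A \emph{shell} is a smooth family of embedded spheres $\Sigma_c$, $c\in[-\epsilon,\epsilon]$, together with two disjoint boxes, satisfying the following conditions.
\begin{enumerate}[(S1)]
\item Each $\Sigma_c$ meets each box in one disk $\{z=z_c\}$, with $z_c$ at distance at least $r$ from the ends of the interval. The centers of these two disks, the \emph{poles}, are the only singular points of the characteristic foliation of $\Sigma_c$.
\item The set $\Sigma_c\cap K$ is finite, and every simple closed curve in $\Sigma_c-K$ has linking number at most $b$ with $K$.
\end{enumerate}
Since $\xi$ is tight, no sphere has a closed leaf. Hence every leaf of $\Sigma_c$ runs from one pole to the other.

\begin{proposition}\label{prop:shells}
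There are shells $\Sigma^1,\dots,\Sigma^N$, with pairwise disjoint boxes, such that
\begin{enumerate}
\item $K$ lies strictly north of the spheres of $\Sigma^1$ and strictly south of the spheres of $\Sigma^N$, and
\item for each $i<N$, the last sphere of $\Sigma^i$ is disjoint from, and north of, the first sphere of $\Sigma^{i+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose regular values $t_-<t_+$ with $K\subset\{t_-<h<t_+\}$. Lemma~\ref{lem:shell} below gives a shell and an interval $(t-\delta,t+\delta)$ for each $t\in[t_-,t_+]$. By compactness we may choose $t_-=t_1,\dots,t_N=t_+$ so that consecutive intervals overlap. The corresponding shells satisfy (1) and (2). The last sentence of the lemma lets us make the axes $\{w=0\}$ of their boxes pairwise disjoint, and we then shrink the boxes.
\end{proof}

We first perturb $h$, keeping it trunk-realizing, so that its characteristic foliations over $[t_-,t_+]$ form a generic one-parameter family; see~\cite{Sotomayor,Giroux}. Then no singular point lies on $K$. Moreover, each level has at most one of the following accidents, and otherwise its singular points are nondegenerate:
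\begin{enumerate}[(i)]
\item one saddle-node;
\item one leaf that is a separatrix at both of its ends;
\item one separatrix that meets $K$.
\end{enumerate}
We call the nondegenerate singular points of index $+1$ \emph{nodes}. No leaf returns to the singular point that it left, since a small perturbation of the sphere would then have a closed leaf. By the Poincar\'e--Bendixson theorem, every leaf therefore joins two distinct singular points.

\begin{lemma}\label{lem:shell}
For each $t\in[t_-,t_+]$ there are $\delta>0$ and a shell, lying in any prescribed neighborhood of $S_t$, with $\Sigma_{-\epsilon}\subset\{h<t-\delta\}$ and $\Sigma_\epsilon\subset\{h>t+\delta\}$. Without changing $\delta$, the axes of its boxes may be taken disjoint from any finite set of compact Reeb segments.
\end{lemma}

\begin{proof}
Write $S=S_t$, oriented as the boundary of its south side. Fix an area form $\Omega$ on $S$ and direct the foliation by the vector field $Y$ with $\iota_Y\Omega=\lambda|_S$. The sign of a singular point is the sign of $\dv Y$.

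Let $\Gamma_+$ consist of the positive singular points together with some of the incoming separatrices of the positive saddles and saddle-nodes. We retain such a separatrix if it misses $K$ and comes from a positive node or a positive saddle-node. By genericity at most one separatrix is discarded, and none is discarded if there is a saddle-node. Define $\Gamma_-$ in the same way, using negative singular points and outgoing separatrices. These are disjoint compact graphs in $S-K$ without directed cycles.

\medskip
\emph{A transverse vector field.} Let $X_H$ be the contact vector field with $\lambda(X_H)=H$. The restriction of $\iota_{X_H}(\lambda\wedge d\lambda)$ to $S$ is
\[\big(H\dv Y-dH(Y)\big)\,\Omega.\]
Near $\Gamma_+$ take $H=e^{-g}$, where $g$ is constant near each singular point and increases quickly along the edges. This is possible because there are no directed cycles. Then $\dv Y+dg(Y)>0$ along $\Gamma_+$, so $X_H$ is positively transverse to $S$ there. Treat $\Gamma_-$ symmetrically, with $H<0$. Patching gives a vector field $X$, positively transverse to $S$, with three properties:
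\begin{itemize}
\item it is a contact vector field near $\Gamma_+\cup\Gamma_-$;
\item it is a constant multiple of $R$ near each singular point;
\item it satisfies $dh(X)=1$ near $K\cap S$.
\end{itemize}

Let $\psi_c$ be the flow of $X$, and fix a small neighborhood $V\subset S^3$ of $\Gamma_+\cup\Gamma_-$. Choose $\epsilon>0$ so small that the following hold for $|c|\leq3\epsilon$. The spheres $\psi_c(S)$ are pairwise disjoint. The map $\psi_c|_V$ is contact and its image misses $K$. The sphere $\psi_c(S)$ has no singular points outside $\psi_c(V)$, and it agrees with $S_{t+c}$ near $K$.

Now suppose that $\Sigma$ is obtained from $S$ by an isotopy supported in $V$, and put $\Sigma_c=\psi_c(\Sigma)$. Then the singular points of $\Sigma_c$ are exactly the images of those of $\Sigma$. Near $K$ the sphere $\Sigma_c$ agrees with $S_{t+c}$, so it has at most $b$ transverse intersections with $K$ of each sign. This gives (S2). If the isotopy is sufficiently $C^0$--small, then $\Sigma_{\pm\epsilon}$ lie on the required sides of $S_{t\pm\delta}$, for a $\delta$ depending only on $X$ and $\epsilon$. It remains to choose $\Sigma$.

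\medskip
\emph{Eliminating the saddles.} If there is a saddle-node, split it into a node and a saddle by a $C^\infty$--small local perturbation. The retained separatrices stay in $V$, and we retain both relevant separatrices of the new saddle.

Form a graph whose vertices are the positive nodes and whose edges are the positive saddles with two retained separatrices. It is a forest, because the elimination lemma would turn a cycle into a closed leaf; see~\cite[Section 4.6]{Geiges}. At most one positive saddle has only one retained separatrix. If there is such a saddle, match it with the node from which that separatrix comes, and make this node the root of its tree. Root the other trees arbitrarily, and match each edge with its endpoint farther from the root. Do the same for the negative singular points.

Every saddle is now joined to a node of the same sign by a leaf in $V$, and the closures of these leaves are pairwise disjoint. The elimination lemma cancels all these pairs by an arbitrarily $C^0$--small isotopy, supported arbitrarily near the leaves. Only nodes remain, and by the Poincar\'e--Hopf theorem there are two of them.

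\medskip
\emph{The poles.} Near a remaining node choose coordinates with $\lambda=dz+2(x\,dy-y\,dx)$, so that the sphere is a graph $z=f(w)$. A small perturbation of $f$ moves the node off the Reeb trajectories through the given segments. After recentering we have $f=O(|w|^2)$. The foliation of the graph of $af$ is defined by a $1$--form whose linearization at $0$ has determinant $4+a^2\det\operatorname{Hess}f(0)$. This is positive for $a=1$, hence for all $a\in[0,1]$. So multiplying $f$ by a cutoff function that varies slowly in $\log|w|$ makes the sphere flat near the node and creates no singular points.

Call the result $\Sigma$. Near each node $X$ is a constant multiple of $R=\partial_z$. The coordinates therefore extend along the flow to a thin box satisfying (S1).
\end{proof}

\section{Holomorphic planes of low index}\label{sec:planes}

In this section $\lambda$ is nondegenerate, and $J_-$ is a generic $\lambda$--compatible almost complex structure on $\R\times S^3$. The $\R$--coordinate is $s$. We use the following facts from~\cite[Sections 3 and 5]{Hutchings}, written in the global trivialization of $\xi$.

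First, let $C$ be a compact somewhere injective holomorphic curve in $[s_-,s_+]\times S^3$, bounded by transverse links $\zeta_\pm$ in the two ends. The relative adjunction formula reads
\begin{equation}\label{eq:adj}
\slk(\zeta_+)-\slk(\zeta_-)=-\chi(C)+2\delta(C),
\end{equation}
where $\delta(C)\geq0$ counts singularities and vanishes exactly when $C$ is embedded.

Second, for an orbit set $\alpha=\{(\alpha_i,m_i)\}$ put
\[Q(\alpha)=\sum_i m_i^2\slk(\alpha_i)+\sum_{i\neq j}m_im_j\lk(\alpha_i,\alpha_j),\qquad I(\alpha)=Q(\alpha)+\sum_i\sum_{k=1}^{m_i}\CZ(\alpha_i^k).\]
A link made of $m_i$--strand braids around the $\alpha_i$ has self-linking number equal to $Q(\alpha)$ plus its total writhe. A holomorphic current from $\alpha$ to $\beta$ has ECH index $I(\alpha)-I(\beta)$, and this is nonnegative. A somewhere injective curve satisfies the index inequality $\ind\leq I-2\delta$. A nontrivial irreducible one has $\ind\geq1$.

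Third, suppose that the negative ends of a somewhere injective curve are at orbits $\gamma_1,\dots,\gamma_k$, possibly multiply covered, with total orbit set $\alpha$. If these ends cut out the link $\zeta$ at $s\ll0$, then the writhe bound gives
\begin{equation}\label{eq:writhe}
I(\alpha)\leq\slk(\zeta)+\sum_{j=1}^k\CZ(\gamma_j).
\end{equation}

Call a finite energy plane \emph{good} if it is embedded, has Fredholm index $1$ or $2$, and meets $\R\times K$ in at most $b$ points. Its \emph{action} is that of its asymptotic orbit.

\begin{proposition}\label{prop:plane}
Suppose there is a good plane of action at most $A$. Then there is an unknotted simple orbit $\gamma$ of action at most $A$, with $0\leq\lk(\gamma,K)\leq b$, such that either $\gamma$ is an untwisted unknot or $K$ is a closed braid with axis $\gamma$.
\end{proposition}

\begin{proof}
Take a good plane $P$ of least action, with asymptotic orbit $\gamma$. By Lemma~\ref{lem:good} below, $\gamma$ is simple and unknotted, with $\slk(\gamma)=-1$ and $0\leq\lk(\gamma,K)\leq b$. If $\ind P=1$, then $\CZ(\gamma)=2$, so $\rho(\gamma)=1$ and we are done.

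Suppose $\ind P=2$, so that $I(\gamma)=2$. Every plane asymptotic to $\gamma$ is embedded by~\eqref{eq:adj}, and it has intersection number $\lk(\gamma,K)$ with $\R\times K$. If the space of these planes were not compact modulo translation, then some sequence would converge to a building with at least two levels~\cite{BEHWZ}. As $\gamma$ is simple, the top level would have positive $d\lambda$--area. Lemma~\ref{lem:break} would then give a good plane of smaller action than $P$.

So the space is compact modulo translation. It consists of embedded genus zero curves of index $2$ with a single end, at a simple orbit of odd index. By~\cite[Proposition 3.2]{CGHP}, the projection of $P$ to $S^3$ is then a global surface of section. Flowing this disk gives an open book with binding $\gamma$ whose pages are transverse to $K$.
\end{proof}

\begin{lemma}\label{lem:good}
The asymptotic orbit of a good plane $P$ is simple and unknotted. It has self-linking number $-1$ and Conley--Zehnder index $\ind P+1$, and its linking number with $K$ lies between $0$ and $b$.
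\end{lemma}

\begin{proof}
Let the orbit be $\gamma^k$, with $\gamma$ simple. Then $\CZ(\gamma^k)=\ind P+1\in\{2,3\}$. By~\cite{HWZII}, the asymptotic winding number of $P$ is at most $\lfloor\CZ(\gamma^k)/2\rfloor=1$. It also equals $1$ plus a nonnegative count of the points at which the projection of $P$ fails to be an immersion transverse to $R$. So the winding number is $1$ and there are no such points.

The asymptotic braid of $P$ is therefore the $(k,1)$--torus braid, of writhe $k-1$. Now~\eqref{eq:adj} gives
\begin{equation}\label{eq:k}
k^2\slk(\gamma)+k-1=-1.
\end{equation}
Thus $k\slk(\gamma)=-1$, so $k=1$ and $\slk(\gamma)=-1$. An embedded plane asymptotic to a simple orbit of index at most $3$ projects to an embedded disk in the complement of that orbit~\cite{HWZII}. Hence $\gamma$ is unknotted, and in particular $\gamma\neq K$. The disk is positively transverse to $K$ and meets it at most $b$ times.
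\end{proof}

\begin{lemma}\label{lem:break}
Let $u_j$ be a sequence of embedded holomorphic disks or planes, each meeting $\R\times K$ in at most $b$ interior points. Suppose that it converges to a building whose lowest levels are $J_-$--holomorphic and run from an orbit set $\alpha\neq\emptyset$ down to the empty set. If $I(\alpha)\leq2$, then every curve in the lowest level covers a good plane.
\end{lemma}

\begin{proof}
The building has genus zero, and by exactness every component of these levels has a positive end. So each has exactly one, and the lowest level consists of covers of somewhere injective planes. All levels have nonnegative ECH index, so the lowest has ECH index at most $2$.

As in the proof of~\cite[Proposition 3.7]{Hutchings}, replace each plane of total multiplicity $d$ by $d$ distinct translates. This gives a somewhere injective curve with the same ECH index. By the index inequality, each underlying plane $P$ satisfies $1\leq\ind P\leq2-2\delta(P)$. Hence $P$ is embedded of index $1$ or $2$.

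The cylinder $\R\times K$ is holomorphic and translation invariant. Its intersections with a cover of $P$ are isolated and positive, so they persist in $u_j$ for large $j$. Thus there are at most $b$ of them.
\end{proof}

\section{Filling the spheres with disks}\label{sec:filling}

Fix shells as in Proposition~\ref{prop:shells}. Let $A$ be three times the maximum of $\int_\Sigma|d\lambda|$ over all their spheres $\Sigma$.

\begin{proposition}\label{prop:exists}
If $\lambda$ is nondegenerate, then there is a good plane of action at most $A$.
\end{proposition}

We work in $W=(-\infty,0]\times S^3$ and identify $\partial W$ with $S^3$. Let $J_+$ be a $\lambda$--compatible structure which, over each box, acts on $\xi$ as the lift of multiplication by $i$ in the $w$--plane. Let $J$ equal $J_+$ for $s\geq-1$ and $J_-$ for $s\leq-2$. In between we require that $J$ be tamed by $d(e^s\lambda)$ and that $(-\infty,0]\times K$ be holomorphic. We choose $J$ generic subject to these conditions. Formula~\eqref{eq:adj} remains valid for $J$.

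Over a box, and for $s\geq-1$, the functions $w$ and
\[v=s-|w|^2+iz\]
are holomorphic coordinates. The level sets $\{v=-a^2+iz_c\}$, for $0<a<r$, are holomorphic disks with boundary on $\Sigma_c$. They shrink to the pole as $a\to0$. We call them \emph{model disks}.

Fix a shell. By the boundary point lemma, the boundary of a nonconstant holomorphic disk in $W$ is positively transverse to $\xi$. Let $\M$ be the space of pairs $(c,u)$, where $u$ is an unparametrized holomorphic disk whose boundary lies on $\Sigma_c$, misses the poles, and meets each leaf exactly once. Choose leaves $\ell_c\subset\Sigma_c$ varying smoothly with $c$, and identify each with $(0,1)$. Recording where $\partial u$ meets $\ell_c$ defines a map
\[e\colon\M\to[-\epsilon,\epsilon]\times(0,1).\]
Apart from the count of intersections with $K$, the next lemma is the usual local theory of Bishop families~\cite{Hofer}.

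\begin{lemma}\label{lem:disks}
Let $(c,u)\in\M$.
\begin{enumerate}
\item The disk $u$ is embedded, $\M$ is a surface, and $e$ is a local diffeomorphism.
\item The interior of $u$ meets $\R\times K$ in at most $b$ points.
\item If $\partial u$ meets the interior of a box, then $u$ is a model disk.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The boundary of $u$ is embedded, so $u$ is somewhere injective. This boundary spans a disk in $\Sigma_c$ with a single node, so it has $\slk=-1$, and $u$ is embedded by~\eqref{eq:adj}. The Maslov index of $u$ depends only on the homotopy class of $\partial u$, so it is $2$, as for the model disks. Such a disk is automatically regular. For fixed $c$ its deformations are spanned by a nowhere vanishing normal section~\cite{Hofer,HLS}. This proves (1).

\medskip
(2) If $\partial u$ misses $K$, then the intersection number of $u$ with $\R\times K$ is $\lk(\partial u,K)$. This is at most $b$ by (S2), and all intersections are positive. In general there are nearby disks whose boundaries miss the finite set $\Sigma_c\cap K$, and interior intersections persist.

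\medskip
(3) Let $G$ be the open subset of $W$, lying over the box, on which $\operatorname{Re}v>-r^2$ and $|\operatorname{Im}v-z_c|<r$. Each level set of $v$ in $G$ is a holomorphic disk or a point. If $\operatorname{Im}v\neq z_c$ on such a disk, then increasing $\operatorname{Re}v$ shrinks it to a point of $\partial W$ while keeping its boundary off $\Sigma_c$. So it has intersection number zero with $u$, and it is disjoint from $u$. Hence $\operatorname{Im}(v\circ u)$ is constant on the nonempty open set $u^{-1}(G)$. Therefore $v\circ u$ is locally constant there, and $u$ is a model disk.
\end{proof}

\begin{lemma}\label{lem:compact}
If there is no good plane of action at most $A$, then $e$ is a diffeomorphism.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:disks}(3), points with second coordinate near $0$ have exactly one preimage. So it suffices to show that the local diffeomorphism $e$ is proper. Take a sequence $(c_j,u_j)$ with $c_j\to c$. We may assume that the $u_j$ are not model disks, so their boundaries stay away from the poles.

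For any nondecreasing function $\phi(s)$ with values in $[0,1]$, Stokes' theorem gives
\[\int u_j^*d(\phi\lambda)\leq\int_{\partial u_j}\lambda\leq A/3.\]
So the energy is bounded. By the compactness theory for Bishop disks~\cite{HWZchar,HS,GZ} together with~\cite{BEHWZ}, a subsequence converges to a building with a main level in $W$ and finitely many lower levels. Every nonconstant component with boundary meets each leaf at least once, so there is just one such component $u_0$. By exactness it is the whole main level.

Thus $u_0$ is a disk with $k\geq0$ negative punctures whose boundary meets each leaf once. If $k=0$, then the sequence converges in $\M$. Suppose that $k>0$. Let $\gamma_1,\dots,\gamma_k$ be the asymptotic orbits and $\alpha$ their total orbit set. Taking $\phi$ constant outside $[-2,-1]$ and proportional to $e^s$ inside shows that the action of $\alpha$ is at most $A$.

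The curve $u_0$ is somewhere injective, and it passes through $(-2,-1)\times(S^3-K)$, where $J$ is generic. So the space of such pairs $(c,u_0)$ is a manifold of the expected dimension, which is $2-\sum_j(\CZ(\gamma_j)-1)$. It is nonempty, so
\[\sum_{j=1}^k\CZ(\gamma_j)\leq k+2.\]
Let $\zeta$ be the link cut out by the negative ends of $u_0$. Since $\slk(\partial u_0)=-1$ and $\chi(u_0)=1-k$, formula~\eqref{eq:adj} gives $\slk(\zeta)\leq-k$. Now~\eqref{eq:writhe} yields $I(\alpha)\leq2$. By Lemmas~\ref{lem:disks}(2) and~\ref{lem:break}, the lowest level covers a good plane. Its action is at most $A$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exists}]
Suppose there is no such plane. By Lemma~\ref{lem:compact}, the disks with boundary on a sphere $\Sigma$ of a shell, together with the two poles, sweep out a map of a $3$--ball to $W$. Its boundary is mapped homeomorphically to $\Sigma$. Call this singular ball $F_\Sigma$.

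For $q\in W-F_\Sigma$, let $n_\Sigma(q)\in\Z/2$ be the intersection number of $F_\Sigma$ with the ray running straight down from $q$. This function is locally constant, and on $\partial W$ it changes value across $\Sigma$. Call the side of $\Sigma$ on which $n_\Sigma=1$ its \emph{small side}. Within a shell $F_\Sigma$ varies continuously, so either all the south sides are small or all the north sides are small. We make two claims.

\medskip
\emph{If $\Sigma$ misses $K$, then $K$ is not on its small side.} In this case the boundary of each disk has linking number zero with $K$. By positivity of intersections $F_\Sigma$ misses $\R\times K$, so $n_\Sigma=0$ on $K$.

\medskip
\emph{If $\Sigma$ and $\Sigma'$ are disjoint, then their small sides do not cover $S^3$.} A disk of $F_\Sigma$ and a disk of $F_{\Sigma'}$ have disjoint boundaries. Their intersection number is constant as the disks vary, and it is zero for disks near the poles. So $F_\Sigma$ and $F_{\Sigma'}$ are disjoint. If the small sides covered $S^3$, then each sphere would lie on the small side of the other. By connectedness we would have $n_\Sigma=1$ on $F_{\Sigma'}$ and $n_{\Sigma'}=1$ on $F_\Sigma$. But the ray running down from a lowest point of $F_\Sigma\cup F_{\Sigma'}$ misses the other ball.

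\medskip
By the first claim and Proposition~\ref{prop:shells}(1), the south sides are small in $\Sigma^1$. By Proposition~\ref{prop:shells}(2), the south side of the last sphere of $\Sigma^i$ and the north side of the first sphere of $\Sigma^{i+1}$ cover $S^3$. So the second claim shows inductively that the south sides are small in every shell. For $\Sigma^N$ this contradicts the first claim.
\end{proof}

One more lemma removes the nondegeneracy hypothesis.

\begin{lemma}\label{lem:limit}
Let $\lambda_j\to\lambda$ in $C^\infty$ be contact forms on $S^3$, and let $\gamma_j$ be an untwisted unknot of $\lambda_j$. If the actions are bounded, then a subsequence converges, with multiplicity one, to an untwisted unknot of $\lambda$.
\end{lemma}

\begin{proof}
A subsequence converges to $\gamma^k$ for some simple orbit $\gamma$ of $\lambda$, and $k\rho(\gamma)=1$ by continuity. In a tubular neighborhood of $\gamma$, framed by the global trivialization, write $\gamma_j$ as the graph of a function $z_j\colon\R/k\Z\to\C$.

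For $0<i<k$, the difference $z_j(t+i)-z_j(t)$ is nowhere zero. It solves a linear equation whose coefficients converge to those of the linearized flow along $\gamma$. After normalizing and passing to a subsequence, it converges to a nonzero periodic solution of the linearized equation. So its winding number is $k\rho(\gamma)=1$. The braid $\gamma_j$ therefore has writhe $k-1$, and~\eqref{eq:k} holds. Thus $k=1$, and $\gamma$ is transversely isotopic to $\gamma_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reeb}]
Choose nondegenerate forms $\lambda_j=f_j\lambda$ converging to $\lambda$ in $C^\infty$, with $f_j=1$ on the boxes and $df_j=0$ along $K$. The usual genericity argument allows these constraints, because every closed orbit leaves the union of the boxes. Then $K$ is an orbit of each $\lambda_j$, and our shells are shells for each $\lambda_j$.

Propositions~\ref{prop:exists} and~\ref{prop:plane} give unknotted orbits $\gamma_j$ of bounded action with $0\leq\lk(\gamma_j,K)\leq b$. A subsequence converges to a cover of a simple orbit $\gamma$ of $\lambda$. Since the unknots $\gamma_j$ are closed braids around $\gamma$, the orbit $\gamma$ is unknotted. In particular $\gamma\neq K$, and $0\leq\lk(\gamma,K)\leq b$.

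If some $\gamma_j$ is a braid axis for $K$, then $\braid(K)\leq b$ and equality holds throughout~\eqref{eq:basic}. Otherwise every $\gamma_j$ is an untwisted unknot, and so is $\gamma$ by Lemma~\ref{lem:limit}.
\end{proof}

\begin{rem}
Read in the other direction, Theorem~\ref{thm:reeb} is a forcing result. If a Reeb flow on the tight $S^3$ has a closed orbit whose bridge index is smaller than its braid index, such as the figure-eight knot, then it also has an untwisted unknot.
\end{rem}

\section{From the monodromy to a Reeb flow}\label{sec:monodromy}

To apply Theorem~\ref{thm:reeb} we need a Reeb flow whose orbits of small period are those of the monodromy flow. The smoothing and the contact form below are of a standard kind; compare~\cite{CottonClay,CH}.

\begin{proof}[Proof of Theorem~\ref{thm:fibered}]
Collapse the boundary of the fiber to a point $p_0$, and let $\varphi$ be the pseudo-Anosov monodromy of the resulting closed surface. It preserves an area form $\omega$. The open book of $K$ is tight, so its fractional Dehn twist coefficient $c$ is positive~\cite{HKM}.

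\medskip
\emph{Smoothing.} Near $p_0$ and near each singular point, say with $k$ prongs, there are polar coordinates $(r,\vartheta)$ in which $\omega$ is a constant multiple of $r\,dr\wedge d\vartheta$. In these coordinates $\varphi$ is the time-one map of a Hamiltonian $a r^2\sin k\vartheta$, followed by a rotation through a multiple of $2\pi/k$. Multiply these Hamiltonians by a function $\chi(r)$ that vanishes for $r\leq\eta$, is strictly increasing on $[\eta,2\eta]$, and equals $1$ for $r\geq2\eta$. This gives a smooth area-preserving map $\varphi'$. It is a rigid rotation on the \emph{inner disks} $\{r\leq\eta\}$.

Outside the inner disks, the new Hamiltonian flow has no constant or closed trajectories. Indeed $r$ is strictly monotone on the invariant rays $\{\sin k\vartheta=0\}$, and $\vartheta$ is strictly monotone in the sectors between them. Also, $\varphi'$ changes $r$ by a factor that is bounded independently of $\eta$. So for small $\eta$, an orbit of period at most $b$ that enters the modified region stays in the coordinate charts, and hence lies in the inner disks. Every other orbit of period at most $b$ is a regular orbit of $\varphi$.

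\medskip
\emph{The contact form.} Remove a smaller round disk about $p_0$ to recover the fiber $F$. Choose a primitive $\beta$ of $\omega$ that equals $x\,d\theta$ near $\partial F$, where $x$ is an outward collar coordinate and $\theta\in\R/\Z$. There $\varphi'$ is the rotation $\theta\mapsto\theta+c$. Since $\Delta_K(1)=\pm1$, the map $\varphi^*-1$ is invertible on $H^1(F,\partial F;\R)$. So after adding to $\beta$ a closed form supported in the interior, we have $\varphi'^*\beta-\beta=df$. We may take $f$ positive and equal to a large constant $C$ near $\partial F$.

The form $\lambda=dz+\beta$ descends to the quotient of $F\times\R$ by $(p,z)\sim(\varphi'(p),z-f(p))$. Its Reeb flow has return map $\varphi'$. Near the boundary put $t=z/C$ and $\theta'=\theta+ct$. Then
\[\lambda=x\,d\theta'+(C-cx)\,dt,\]
and the $t$--circles are meridians of $K$ by the definition of $c$. Extend this formula up to $x=C/c$ and collapse the $t$--circles there. We obtain a contact form on $S^3$ that is supported by the open book of $K$, and hence tight~\cite{Hedden}. The knot $K$ is a closed orbit. The other orbits in the added solid torus, and those coming from the inner disk at $p_0$, have slope $1/c$. They are satellites of $K$ with nonzero winding number, so they are knotted.

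\medskip
\emph{Conclusion.} Theorem~\ref{thm:reeb} gives an unknotted Reeb orbit $\gamma$ of period at most $b$. It has zero twisting unless $\bridge(K)=\braid(K)=b$. If $\gamma$ is a regular orbit of $\varphi$, then its twisting is its degeneracy slope and we are done.

Otherwise $\gamma$ lies in the solid torus swept out by the inner disks along a singular orbit $\sigma$. There the flow rotates rigidly at the rate of the degeneracy slope $q/p$ of $\sigma$. So $\gamma$ is either $\sigma$, with twisting $q/p$, or the $(p,q)$--cable of $\sigma$, with twisting $pq$. In both cases $\sigma$ is unknotted and has period at most $b$. If $\gamma$ has zero twisting, then $q=0$ and $\sigma$ is untwisted.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} K.~L. Baker and M.~Kegel, \emph{Census L-space knots are braid positive, except for one that is not}, Algebr. Geom. Topol. 24 (2024), 569--586.

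\bibitem{BM} K.~L. Baker and K.~Motegi, \emph{Seifert vs. slice genera of knots in twist families and a characterization of braid axes}, Proc. Lond. Math. Soc. 119 (2019).

\bibitem{BEHWZ} F.~Bourgeois, Y.~Eliashberg, H.~Hofer, K.~Wysocki and E.~Zehnder, \emph{Compactness results in symplectic field theory}, Geom. Topol. 7 (2003).

\bibitem{CW} A.~Cioba and C.~Wendl, \emph{Unknotted Reeb orbits and nicely embedded holomorphic curves}, arXiv:1609.01660.

\bibitem{CH} V.~Colin and K.~Honda, \emph{Reeb vector fields and open book decompositions}, J. Eur. Math. Soc. 15 (2013).

\bibitem{CottonClay} A.~Cotton-Clay, \emph{Symplectic Floer homology of area-preserving surface diffeomorphisms}, Geom. Topol. 13 (2009).

\bibitem{CGHP} D.~Cristofaro-Gardiner, M.~Hutchings and D.~Pomerleano, \emph{Torsion contact forms in three dimensions have two or infinitely many Reeb orbits}, Geom. Topol. 23 (2019).

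\bibitem{DR} P.~Dehornoy and A.~Rechtman, \emph{The trunkenness of a volume-preserving vector field}, arXiv:1606.01639.

\bibitem{Eliashberg} Y.~Eliashberg, \emph{Filling by holomorphic discs and its applications}, in Geometry of low-dimensional manifolds 2, Cambridge Univ. Press, 1990.

\bibitem{Geiges} H.~Geiges, \emph{An introduction to contact topology}, Cambridge Univ. Press, 2008.

\bibitem{GZ} H.~Geiges and K.~Zehmisch, \emph{How to recognise a $4$-ball when you see one}, arXiv:1104.1543.

\bibitem{Ghiggini} P.~Ghiggini, \emph{Knot Floer homology detects genus-one fibred knots}, Amer. J. Math. 130 (2008).

\bibitem{GS} P.~Ghiggini and G.~Spano, \emph{Knot Floer homology of fibred knots and Floer homology of surface diffeomorphisms}, preprint, 2022.

\bibitem{Ghys} \'E.~Ghys, \emph{Right-handed vector fields \& the Lorenz attractor}, Jpn. J. Math. 4 (2009).

\bibitem{Giroux} E.~Giroux, \emph{Structures de contact en dimension trois et bifurcations des feuilletages de surfaces}, Invent. Math. 141 (2000).

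\bibitem{HRW} J.~Hanselman, J.~Rasmussen and L.~Watson, \emph{Bordered Floer homology for manifolds with torus boundary via immersed curves}, J. Amer. Math. Soc. 37 (2024).

\bibitem{Hedden} M.~Hedden, \emph{Notions of positivity and the Ozsv\'ath--Szab\'o concordance invariant}, J. Knot Theory Ramifications 19 (2010).

\bibitem{Himeno1} K.~Himeno, \emph{Non-braid positive hyperbolic L-space knots}, preprint.

\bibitem{Himeno2} K.~Himeno, \emph{The bridge index and the braid index for twist positive knots}, preprint.

\bibitem{Hofer} H.~Hofer, \emph{Pseudoholomorphic curves in symplectizations with applications to the Weinstein conjecture in dimension three}, Invent. Math. 114 (1993).

\bibitem{HLS} H.~Hofer, V.~Lizan and J.-C. Sikorav, \emph{On genericity for holomorphic curves in four-dimensional almost-complex manifolds}, J. Geom. Anal. 7 (1997).

\bibitem{HWZII} H.~Hofer, K.~Wysocki and E.~Zehnder, \emph{Properties of pseudo-holomorphic curves in symplectisations II: embedding controls and algebraic invariants}, Geom. Funct. Anal. 5 (1995).

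\bibitem{HWZchar} H.~Hofer, K.~Wysocki and E.~Zehnder, \emph{A characterisation of the tight three-sphere}, Duke Math. J. 81 (1995).

\bibitem{HWZunknotted} H.~Hofer, K.~Wysocki and E.~Zehnder, \emph{Unknotted periodic orbits for Reeb flows on the three-sphere}, Topol. Methods Nonlinear Anal. 7 (1996).

\bibitem{HWZconvex} H.~Hofer, K.~Wysocki and E.~Zehnder, \emph{The dynamics on three-dimensional strictly convex energy surfaces}, Ann. of Math. 148 (1998).

\bibitem{HKM} K.~Honda, W.~Kazez and G.~Mati\'c, \emph{Right-veering diffeomorphisms of compact surfaces with boundary}, Invent. Math. 169 (2007).

\bibitem{HS} U.~Hryniewicz and P.~Salom\~ao, \emph{On the existence of disk-like global sections for Reeb flows on the tight $3$-sphere}, Duke Math. J. 160 (2011).

\bibitem{Hutchings} M.~Hutchings, \emph{Lecture notes on embedded contact homology}, in Contact and symplectic topology, Bolyai Soc. Math. Stud. 26, 2014.

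\bibitem{JMZ} A.~Juh\'asz, M.~Miller and I.~Zemke, \emph{Knot cobordisms, bridge index, and torsion in Floer homology}, J. Topol. 13 (2020).

\bibitem{KM} S.~Krishna and H.~Morton, \emph{Twist positivity, L-space knots, and concordance}, arXiv:2211.17109.

\bibitem{LC} P.~Lambert-Cole, \emph{The wrappingness and trunkenness of volume-preserving flows}, arXiv:2403.05511.

\bibitem{Ni07} Y.~Ni, \emph{Knot Floer homology detects fibred knots}, Invent. Math. 170 (2007).

\bibitem{Ni22} Y.~Ni, \emph{Knot Floer homology and fixed points}, preprint, 2022.

\bibitem{Ozawa} M.~Ozawa, \emph{Waist and trunk of knots}, Geom. Dedicata 149 (2010).

\bibitem{Prasad} R.~Prasad, \emph{Volume-preserving right-handed vector fields are conformally Reeb}, arXiv:2201.12935.

\bibitem{Schubert} H.~Schubert, \emph{\"Uber eine numerische Knoteninvariante}, Math. Z. 61 (1954).

\bibitem{Sotomayor} J.~Sotomayor, \emph{Generic one-parameter families of vector fields on two-dimensional manifolds}, Publ. Math. IH\'ES 43 (1974).

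\bibitem{Convex26} \emph{Right-handedness on strictly convex energy levels and a conjecture of Ghys}, arXiv:2612.41346.

\end{thebibliography}

\end{document}
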